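\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\EB}{E_N^{\mathrm{Bog}}}
\newcommand{\sym}{\operatorname{sym}}

\title{Third order energy asymptotics and excitation spectrum of a hard-sphere gas in the Gross-Pitaevskii regime}
\author{Claude}
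\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ bosons on the three-dimensional unit torus, subject to a hard core of radius $\fa/N$. For every $\fa>0$ we determine the ground state energy, from above and from below, up to an error of order $1/N$. The expansion contains Bogoliubov's term of order one and Wu's term of order $(\log N)/N$. We also show that the low-lying eigenvalues are those of Bogoliubov theory, and that low-energy states have a bounded number of particles outside the condensate. The proof combines a Jastrow state without long-distance cutoff, corrected by a three-body factor, with an exact identity for the kinetic energy of one particle moving among the others.
\end{abstract}

\section{Introduction and main result}

According to Lee, Huang and Yang \cite{LHY} and to Wu \cite{Wu}, a dilute gas of bosonic hard spheres with density $\rho$ and scattering length $\fa$ has the ground state energy per particle
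\begin{equation}\label{eq:Wu}
e(\rho)=4\pi\fa\rho\Big[1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}+8\Big(\frac{4\pi}{3}-\sqrt3\Big)\rho\fa^3\log(\rho\fa^3)+\dots\Big].
\end{equation}
The same formula is expected for other repulsive interactions. Its first term was proved in \cite{Dy,LY}. For the second term, the lower bound is due to \cite{FS1,FS2}, and the upper bound for integrable potentials to \cite{YY,BCS}. For hard spheres, an upper bound with a correction of the right order was found in \cite{BCGOPS}, and the right constant was recently obtained in \cite{BBCOS1,BBCOS2}. The third term is known as an upper bound for square integrable potentials \cite{BOSS}.

More is known in the Gross-Pitaevskii regime, where $N$ particles on the unit torus $\Lambda$ interact through a potential $N^2V(N\cdot)$ with scattering length $\fa/N$. Let $\Lambda^*_+=2\pi\mathbb Z^3\setminus\{0\}$, let $G(x)=\sum_{p\in\Lambda_+^*}e^{ip\cdot x}/p^2$ be the Green function of the torus, and set
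\begin{equation}\label{eq:eL}
e_\Lambda=-16\pi^2\lim_{x\to0}\Big[G(x)-\frac1{4\pi|x|}\Big],\qquad \varepsilon_p=\sqrt{|p|^4+16\pi\fa p^2},
\end{equation}
\begin{equation}\label{eq:EB}
\EB=4\pi\fa(N-1)+e_\Lambda\fa^2-\frac12\sum_{p\in\Lambda_+^*}\Big[p^2+8\pi\fa-\varepsilon_p-\frac{(8\pi\fa)^2}{2p^2}\Big].
\end{equation}
For radial, compactly supported $0\le V\in L^3$, Boccato, Brennecke, Cenatiempo and Schlein \cite{BBCS1,BBCS2} proved condensation with the optimal rate. They also showed that the ground state energy is $\EB+o(1)$ and that the excitation energies are asymptotically sums of the $\varepsilon_p$. Simpler proofs appeared in \cite{HST,Br}. For the same potentials, Caraci, Olgiati, Saint Aubin and Schlein \cite{COSS} identified the next term in the energy, of order $(\log N)/N$. Their error is $\cO((\log N)^{1/2}/N)$, and they remark that it can be reduced to $\cO(1/N)$.

These results require an integrable potential. For hard spheres, Basti, Cenatiempo, Olgiati, Pasqualetti and Schlein \cite{BCOPS} proved the upper bound $\EB+CN^{-\epsilon}$, for some $\epsilon>0$, and left the lower bounds for the ground state energy and the excited eigenvalues open. The thermodynamic estimates quoted above do not resolve the lattice sum in \eqref{eq:EB}. Results on condensation that allow for a hard core, such as \cite{LS,Ju} or the recent preprint \cite{OAI} on the thermodynamic limit, concern the fraction of excited particles rather than a bound of order one on their number.

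Here we prove the missing lower bounds and carry the expansion to third order. Let $\alpha=\fa/N$. For $n\le N$, let $\cQ_n$ be the space of symmetric functions in $H^1(\Lambda^n)$ that vanish almost everywhere on $\bigcup_{i<j}\{|x_i-x_j|\le\alpha\}$, distances being measured on the torus. Let $H_n$ be the operator defined by the form $\int|\nabla\xi|^2$ on $\cQ_n$, and $E_n$ its ground state energy. We list the eigenvalues of $H_N$, with multiplicity, as $E_N=E_N^{(0)}\le E_N^{(1)}\le\dots$. In the same way, $0=\lambda^{(0)}<\lambda^{(1)}\le\dots$ lists the numbers
\[
\lambda_\bn=\sum_{p\in\Lambda_+^*}n_p\varepsilon_p ,
\]
where $\bn=(n_p)$ runs over the finitely supported sequences of non-negative integers. Finally, $\fp_j$ denotes integration over $x_j$, $\fq_j=1-\fp_j$, and $\cN_+=\sum_j\fq_j$ counts the particles outside the condensate.

\begin{theorem}\label{thm:main}
Let $\fa>0$. There are constants $C,C_j$, depending on $\fa$, with the following properties.
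\begin{itemize}
\item[(i)] For all sufficiently large $N$,
\begin{equation}\label{eq:main}
\Big|E_N-\EB+64\pi\Big(\frac{4\pi}3-\sqrt3\Big)\fa^4\,\frac{\log N}N\Big|\le\frac CN .
\end{equation}
\item[(ii)] For every fixed $j$ and all sufficiently large $N$,
\[
\big|E_N^{(j)}-E_N-\lambda^{(j)}\big|\le C_jN^{-1/2}.
\]
\item[(iii)] For all sufficiently large $N$ and all $\xi\in\cQ_N$,
\[
\langle\xi,\cN_+\xi\rangle\le C\,\langle\xi,(H_N-E_N+1)\xi\rangle .
\]
\end{itemize}
\end{theorem}

{\it Remarks.}

\medskip
1) Part (i) contains the main theorem of \cite{BCOPS}. It adds the lower bound and shows that $E_N-\EB$ is negative and exactly of order $(\log N)/N$. The coefficient agrees with \eqref{eq:Wu}, since the gas parameter equals $\fa^3/N^2$. To our knowledge, Wu's term had not been derived for hard spheres before, even as a one-sided bound. Our constants are not uniform in $\fa$, and we make no claim about the thermodynamic limit.

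\medskip
2) In \cite{BCOPS}, $e_\Lambda$ is written as a conditionally convergent sum. The constant produced by the proof there, at the end of Section 6, is called $6\pi I_0$; a factor $4$ in front of the sum is missing from the formula in the introduction of that paper. It satisfies $-12\pi\ell^{-3}\int_{|x|\le\ell}G=6\pi(I_0-\ell^{-1}-4\pi\ell^2/15)$. Letting $\ell\to0$ shows that it coincides with \eqref{eq:eL}.

\medskip
3) The proof also shows that the ground state is, up to a phase, within $CN^{-1/2}$ in $L^2(\Lambda^N)$ of the normalized Jastrow function of Section \ref{sec:jas}.

\bigskip
The trial states of \cite{BCOPS,BBCOS1} use a Jastrow factor \cite{Ja} at short distances and a Bogoliubov transformation at large ones. We use instead a Jastrow factor on all scales, with Bogoliubov's correlations built into the pair function, and multiply it by a three-body factor. Wave functions of this type are classical in the physics literature \cite{BZ,Fe}. In the Gross-Pitaevskii regime, the square of the Jastrow factor is a mean-field Gibbs measure with a bounded partition function, and this makes precise computations possible. Uniform bounds on such partition functions have recently been studied in \cite{DJ,WZ,DGR}; we include a short proof of the one we need.

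To get lower bounds, we show that the trial state solves the eigenvalue equation up to an error of size $N^{-1/2}$, in the norm dual to the energy norm. Once a spectral gap is known, the error in the energy is quadratic in this quantity, as in Temple's inequality.

The required control of general low-energy states comes from completing a square in the kinetic energy of a single particle. This step is related to Dyson's lemma with a momentum cutoff \cite{LSS} and to the squares used in \cite{FS1,Br,BBCO}. The point here is to compare the wave function with a \emph{linear} superposition of potentials generated by charged spheres. The hard core enters only through the vanishing of spherical means, and the resulting identity \eqref{eq:square} holds for every configuration of the other particles, however clustered.

Sections \ref{sec:jas} and \ref{sec:enF} treat the Jastrow factor, and Section \ref{sec:three} the three-body factor. Section \ref{sec:trial} estimates the error in the eigenvalue equation and gives the upper bound in \eqref{eq:main}. The a priori bounds are proved in Section \ref{sec:apriori}, and excited states are constructed in Section \ref{sec:exc}. Section \ref{sec:proof} concludes the proof. Two explicit computations are placed in the appendices.

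Throughout, $N$ is large, and $A\lesssim B$ means $A\le CB$ with $C$ independent of $N$. In particular, $\alpha$ and $1/N$ are interchangeable in estimates. We write $\|\cdot\|$ for the $L^2$ norm, $\varphi=\sum_p\widehat\varphi_pe^{ip\cdot x}$, $\varphi_{ij}=\varphi(x_i-x_j)$ and $d(x)=|x|+\alpha$. For three points we set
\[
s=\min\{d_{12},d_{13},d_{23}\},\qquad r=\max\{d_{12},d_{13},d_{23}\}.
\]
Integrals of functions of $s$ and $r$ are estimated by dyadic summation: the set where $s\simeq s_0$ and $r\simeq r_0$ has measure $\lesssim s_0^3r_0^3$.

\section{The Jastrow factor and its correlation functions}\label{sec:jas}

For $p\in\Lambda_+^*$, define $w_p>0$ by
\begin{equation}\label{eq:w}
p^2(w_p+w_p^2)=4\pi\fa,\qquad\text{that is,}\qquad \varepsilon_p=p^2(1+2w_p).
\end{equation}
Put $w_0=0$ and $w(x)=\sum_pw_pe^{ip\cdot x}$. The function $v(x)=w(x)-\fa/|x|$ is Lipschitz continuous (see Appendix \ref{app:two}). Let $\theta=(1+v(0)/N)^{-1}$, and fix a smooth $\chi$ with $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. We set $f(x)=0$ for $|x|\le\alpha$ and
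\begin{equation}\label{eq:f}
f(x)=1-\frac\theta Nw(x)+\frac\theta N\chi(|x|/\alpha)\big(v(x)-v(0)\big)\qquad\text{for }|x|>\alpha .
\end{equation}
Further, let
\[
\omega=1-f,\qquad D=-\one(|x|>\alpha)\Delta f,\qquad k_\omega(x)=\sum_pp^2\widehat\omega_p^2e^{ip\cdot x}.
\]

\begin{lemma}\label{lm:f}
The function $f$ is even and Lipschitz continuous. It equals $\theta(1-\alpha/|x|)$ for $\alpha\le|x|\le2\alpha$, and $f\ge1/3$ for $|x|\ge2\alpha$. Off the sphere $|x|=\alpha$,
\begin{equation}\label{eq:om}
|\nabla^j\omega|\lesssim\frac{\alpha}{d^{j+1}}\quad(j=0,1,2),\qquad \omega\ge\frac\alpha{2d}-C\alpha,\qquad|D|\lesssim\frac\alpha d,\qquad|k_\omega|\lesssim\frac{\alpha^2}d .
\end{equation}
The distribution $-\Delta\omega+D$ is a positive measure, and
\begin{equation}\label{eq:omp}
p^2|\widehat\omega_p|\lesssim\alpha,\qquad\widehat\omega_p=\frac{\theta w_p}N+\cO(\alpha^3),\qquad J:=\int\omega^2k_\omega=16\pi^2\alpha^4\log N+\cO(\alpha^4).
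\end{equation}
The function $u=D/f-(N-2)k_\omega-\EB/(N(N-1))$, with $D/f=0$ on the core, satisfies
\begin{equation}\label{eq:u}
\|u\|\lesssim\alpha^{3/2},\qquad\|u\|_1\lesssim\alpha^2,\qquad\Big|\int u\Big|\lesssim\alpha^3\log N,\qquad\int uf^2=-NJ+\cO(\alpha^3).
\end{equation}
\end{lemma}

The proof is given in Appendix \ref{app:two}. In the rest of this section, $n\le N$ is such that $N-n$ stays bounded. We set
\[
F_n=\prod_{1\le i<j\le n}f_{ij},\qquad F=F_N ,
\]
and write $F_n^{(I)}$ for the product from which the particles in $I$ have been removed. Since $f\le1+C\alpha$, we have $F_n^{(I)}\lesssim F_n^{(I')}$ whenever $I\subset I'$ and $|I'|$ is bounded.

For a kernel $k$ on $\Lambda^m$, let
\[
U(k)=\sum_{i_1,\dots,i_m\text{ distinct}}k(x_{i_1},\dots,x_{i_m}),
\]
the sum running over the particles present. It depends only on the symmetrization $\sym k$. We call $k$ \emph{degenerate} in $x_i$ if $\fp_ik=0$, and simply degenerate if this holds for all $i$.

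\begin{lemma}\label{lm:Z}
We have $1\lesssim\|F_n\|\le\|F_n\|_4\lesssim1$.
\end{lemma}

\begin{proof}
Let $l=\one(|x|\ge2\alpha)\log f$. By Lemma \ref{lm:f}, $\|l\|\lesssim\alpha$ and $|\int l|\lesssim\alpha^2$, so that $\|U(l)\|\lesssim1$. Outside a set of measure $\cO(N^2\alpha^3)$ we have $F_n=e^{U(l)/2}$. Chebyshev's inequality gives the lower bound.

For the upper bound we use $F_n^4\le e^{-2U(\omega)}$. Fix a small $t>0$. Since $\widehat\omega_p\ge-C\alpha^3$,
\[
U(e^{t\Delta}\omega)=\sum_pe^{-tp^2}\widehat\omega_p\Big(\Big|\sum_je^{ip\cdot x_j}\Big|^2-n\Big)\ge-C_t .
\]
The remainder $\varphi=\omega-e^{t\Delta}\omega=\int_0^te^{\tau\Delta}(-\Delta\omega)\,d\tau$ has mean zero. From $-\Delta\omega\ge-C\alpha/|x|$ and $|\widehat\varphi_p|\lesssim\alpha\min\{t,p^{-2}\}$ we get $\varphi\ge-C\alpha$ and $\|\varphi\|\le C\alpha t^{1/4}$. Here and in the rest of the proof, $C$ does not depend on $t$.

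Regard the $x_j$ as independent uniform variables and let $S_k=\sum_{j<k}\varphi(\cdot-x_j)$. Then $-2U(\varphi)=\sum_k\delta_k$, with martingale differences $\delta_k=-4S_k(x_k)\le C$. Thus $\int e^{2\delta_k}dx_k\le\exp(C\|S_k\|^2)$, and $\exp\sum_k(2\delta_k-C\|S_k\|^2)$ has integral at most one. The inequalities of Cauchy-Schwarz and Jensen give
\[
\Big(\int e^{-2U(\varphi)}\Big)^2\le\int e^{C\sum_k\|S_k\|^2}\le\max_k\int e^{CN\|S_k\|^2}.
\]
The variable $\|S_k\|$ has mean at most $\sqrt N\|\varphi\|$, and it changes by at most $2\|\varphi\|$ when one $x_j$ is changed. By the bounded differences inequality, it exceeds $(1+y)\sqrt N\|\varphi\|$ with probability at most $e^{-y^2/2}$. As $N^2\|\varphi\|^2\le Ct^{1/2}$, the last integral is bounded if $t$ is small.
\end{proof}

Expanding the square and using $F_n^{(ij)}F_n^{(kl)}\lesssim(F_n^{(ijkl)})^2$, we obtain from Lemma \ref{lm:Z} that
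\begin{equation}\label{eq:pos}
\Big\|\sum_{i\ne j}|\varphi_{ij}|F_n^{(ij)}\Big\|\lesssim N\|\varphi\|+N^2\|\varphi\|_1
\end{equation}
for all $\varphi\in L^2(\Lambda)$. The next lemma exploits cancellations as well. It rests on an orthogonality argument familiar from kinetic theory, see \cite{BGS}.

\begin{lemma}\label{lm:U}
Fix $m$. For $k\in L^2(\Lambda^m)$ and $I\subset\{1,\dots,m\}$, let $k_I=\prod_{i\in I}\fq_i\prod_{i\notin I}\fp_i\,k$. Then
\[
\|F_nU(k)\|\lesssim\sum_IN^{m-|I|/2}\|k_I\| .
\]
\end{lemma}

\begin{proof}
Since $k=\sum_Ik_I$, it suffices to show $\|F_nU(k)\|^2\lesssim N^m\|k\|^2$ for symmetric degenerate $k$. We expand the square and sort the terms by the number $j$ of common indices:
\[
\|F_nU(k)\|^2\lesssim\sum_{j=0}^mN^{2m-j}\int_{\Lambda^j}\big|\big\langle k(x,\cdot)\otimes\overline{k(x,\cdot)},F_n^2(x,\cdot)\big\rangle_{L^2(\Lambda^{n-j})}\big|\,dx .
\]
The tensor product is a degenerate function of $2(m-j)$ variables. Placing it on the different subsets of the $n-j$ free variables produces $\binom{n-j}{2(m-j)}$ orthogonal functions. They all have the same scalar product with the symmetric function $F_n^2(x,\cdot)$, whose norm is $\lesssim\|F_{n-j}\|_4^2\lesssim1$. By Bessel's inequality, this scalar product is $\lesssim N^{-(m-j)}\|k(x,\cdot)\|^2$.
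\end{proof}

Let $Z_n=\|F_n\|^2$, and let $\bE_n$ be the expectation with respect to $F_n^2/Z_n$. The $m$-particle marginal of this density is
\[
\mu_n^{(m)}=R_n^{(m)}\prod_{i<j\le m}f_{ij}^2,\qquad R_n^{(m)}=\frac{Z_{n-m}}{Z_n}\,\bE_{n-m}\prod_{i=1}^m(1+\eta_{x_i}),
\]
where $\eta_y=\prod_jf^2(y-x_j)-1$, the product running over the integrated particles.

\begin{lemma}\label{lm:R}
For fixed $m$ we have $R_n^{(m)}=1+\cO(\alpha)$, uniformly on $\Lambda^m$. For every degenerate kernel $k$ on $\Lambda^3$,
\begin{equation}\label{eq:R3}
\Big|\int kR_N^{(3)}\Big|\lesssim\alpha^2\int|k|\,s^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega^\circ=\omega-\widehat\omega_0$ and
\[
\ell_y=-2\sum_j\omega^\circ(y-x_j),\qquad\sigma_y^2=\ell_y^2+\sum_j\omega^2(y-x_j)+\alpha .
\]
Then
\begin{equation}\label{eq:eta}
|\eta_y|\lesssim\sigma_y,\qquad|\eta_y-\ell_y|\lesssim\sigma_y^2,\qquad\bE_n\sigma_y^4\lesssim\alpha^2 .
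\end{equation}
For small $\sigma_y$, the first two bounds follow by expanding $\log f$. Otherwise they hold because $\eta_y$ is bounded. The third follows from Lemma \ref{lm:U}, with $\|\omega\|\lesssim\alpha$ and $\|\omega\|_4^4\lesssim\alpha^3$.

By translation invariance, $\bE_n\ell_y=0$. Hence $\bE_{n-m}\prod_i(1+\eta_{x_i})=1+\cO(\alpha)$. The normalization of $\mu_n^{(m)}$ now forces $Z_{n-m}/Z_n=1+\cO(\alpha)$, and the first claim follows. In particular, $\|\mu_n^{(2)}-1\|\lesssim\alpha$.

Next we show that functions $\varphi,\varphi_2,\varphi_3$ with mean zero satisfy
\begin{equation}\label{eq:T}
T_n(\varphi):=\int(\varphi\otimes\varphi_2\otimes\varphi_3)\,\mu_n^{(3)}=\cO\big(\alpha^2\|\varphi\|\|\varphi_2\|\|\varphi_3\|\big).
\end{equation}
Assume that the three norms equal one. Let $V_2$ and $V_3$ be the averages of $\varphi_2\otimes\varphi_3$ and $\varphi\otimes\varphi_2\otimes\varphi_3$ over all pairs and triples of $n-1$ particles. By Lemma \ref{lm:U}, $\bE_{n-1}|V_j|^2\lesssim\alpha^j$. We single out one of the $n$ particles and call its position $y$. If it is not an argument of the three functions, we find from \eqref{eq:eta} and $\int\ell_y\,dy=0$ that
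\[
T_n(\varphi)=\frac{Z_{n-1}}{Z_n}\bE_{n-1}\Big[V_3\Big(1+\int\eta_y\,dy\Big)\Big]=T_{n-1}(\varphi)+\cO(\alpha^{5/2}).
\]
If it is the argument of $\varphi$, we find instead
\[
\begin{split}
T_n(\varphi)&=\frac{Z_{n-1}}{Z_n}\bE_{n-1}\Big[V_2\int\varphi(y)\eta_y\,dy\Big]=-2\,\bE_{n-1}\Big[V_2\sum_j(\omega*\varphi)(x_j)\Big]+\cO(\alpha^2)\\
&=-2(n-3)\,T_{n-1}(\omega*\varphi)+\cO(\alpha^2).
\end{split}
\]
In the last step, the terms with coinciding indices were bounded by $C\|\omega*\varphi\|_\infty\|\mu_{n-1}^{(2)}-1\|\lesssim\alpha^2$. Together, the two relations give $T_n(\varphi+2(n-3)\omega*\varphi)=\cO(\alpha^2)$. Since $1+2(n-3)\widehat\omega_p\ge1/2$ for all $p$, this proves \eqref{eq:T}.

For degenerate $k$, only the term $\bE_{N-3}[\eta_{x_1}\eta_{x_2}\eta_{x_3}]$ contributes to $\int kR_N^{(3)}$. By \eqref{eq:eta}, it equals $\bE_{N-3}[\ell_{x_1}\ell_{x_2}\ell_{x_3}]+\cO(\alpha^2)$. Let $\varphi_i=\omega^\circ(x_i-\cdot)$, so that $\|\varphi_i\|\lesssim\alpha$ and $\|\varphi_i\varphi_j\|\lesssim\alpha^2s^{-1/2}$ for $i\ne j$. In the product of the three sums, the terms with distinct indices contribute $\cO(\alpha^2)$ by \eqref{eq:T}. The others are bounded by
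\[
C\big(N+N^2\|\mu^{(2)}_{N-3}-1\|\big)\alpha^3s^{-1/2}\lesssim\alpha^2s^{-1/2}.\qedhere
\]
\end{proof}

\section{Energy of the Jastrow factor}\label{sec:enF}

Outside the core let $b=\nabla f/f$ and $\beta=b-\nabla f$. These functions are odd, and $f|\beta|\lesssim\alpha^2/d^3$. We also use $\tilde b=\one(|x|\ge2\alpha)b$, which is bounded by $C\alpha/d^2$. Define
\[
h=\sym\big[\nabla f_{12}\cdot\nabla f_{13}-(k_\omega)_{23}\big],\qquad h_1=\sym\big[b_{12}\cdot b_{13}-\nabla f_{12}\cdot\nabla f_{13}\big],
\]
and let $\tilde h_1$ be defined like $h_1$, with $\tilde b$ in place of $b$. The kernel $h$ is degenerate, because $\int\nabla f_{12}\cdot\nabla f_{13}\,dx_1=(k_\omega)_{23}$. On the set $\{F>0\}$, differentiation gives
\begin{equation}\label{eq:loc}
-\Delta F/F=U(D/f)-U(b_{12}\cdot b_{13})=\EB+U(u)-U(h)-U(h_1).
\end{equation}
The distribution $\Delta F$ also contains surface terms on $\{|x_i-x_j|=\alpha\}$. Functions in $\cQ_N$ have zero trace there, so these terms never contribute. The same applies to the multiples of $F$ considered later.

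We have
\begin{equation}\label{eq:h}
|h|\lesssim\frac{\alpha^2}{sr^3},\qquad f_{12}f_{13}f_{23}|h_1|+|\tilde h_1|\lesssim\frac{\alpha^3}{s^2r^3}.
\end{equation}
For $r\le10s$, this is immediate from \eqref{eq:om}. If $r>10s$ and, say, $s=d_{12}$, we combine the terms centered at $x_1$ and $x_2$. For $h$ this gives $\nabla f_{12}\cdot(\nabla f_{13}-\nabla f_{23})$, and for $h_1$ it gives $\beta_{12}\cdot(b_{13}-b_{23})+\nabla f_{12}\cdot(\beta_{13}-\beta_{23})$. The differences of $\nabla f$ and of $b$ are $\cO(\alpha s/r^3)$. All other terms are bounded directly, and $\tilde h_1$ is treated like $h_1$.

\begin{prop}\label{prop:F}
We have $\langle F,H_NF\rangle/\|F\|^2=\EB-48\pi^2\fa^4(\log N)/N+\cO(\alpha)$.
\end{prop}

\begin{proof}
We take the expectation of \eqref{eq:loc}. By Lemma \ref{lm:R} and \eqref{eq:u}, $\bE_NU(u)=-N^3J+\cO(\alpha)$.

For even functions $\varphi,\varphi',\varphi''$, consider
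\[
B(\varphi,\varphi',\varphi'')=\int\nabla\varphi_{12}\cdot\nabla\varphi'_{13}\,\varphi''_{23}=\sum_pp^2\widehat\varphi_p\widehat\varphi'_p\widehat\varphi''_p .
\]
This form is totally symmetric, it vanishes if one entry is constant, and $B(\omega,\omega,\omega^2)=J$. Let $a_j=(1-f^j)/j$. By Lemma \ref{lm:R} and \eqref{eq:h},
\[
\int h_1\mu_N^{(3)}=B(a_2,a_2,f^2)-B(a_3,a_3,f^2)+\cO(\alpha^4)=-2B(a_2,a_2+a_3,a_2-a_3)+\cO(\alpha^4).
\]
Here $\nabla a_j=\nabla\omega+\cO(\alpha^2/d^3)$ and $a_2-a_3=\omega^2/2-\omega^3/3$. With $d^{-2}*d^{-3}\lesssim d^{-2}\log(2d/\alpha)$, we obtain $\int h_1\mu_N^{(3)}=-2J+\cO(\alpha^4)$.

Finally, we write $\mu_N^{(3)}=R_N^{(3)}+(f_{12}^2f_{13}^2f_{23}^2-1)R_N^{(3)}$. Both parts of Lemma \ref{lm:R}, together with $\int|h|/s\lesssim\alpha^2$, give
\[
\int h\mu_N^{(3)}=\int hf_{12}^2f_{13}^2f_{23}^2+\cO(\alpha^4).
\]
We expand the product in the three functions $f_{ij}^2-1$. The terms of order zero and one vanish, since $h$ is degenerate. The other terms add up to $4(\omega_{12}\omega_{13}+\omega_{12}\omega_{23}+\omega_{13}\omega_{23})+\cO(\alpha^3/(s^2r))$, and the error contributes $\cO(\alpha^4)$ by \eqref{eq:h}. Therefore
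\[
\int h\mu_N^{(3)}=4\Big[2B(\omega^2/2,\omega,\omega)-\sum_pp^2\widehat\omega_p^4-2\widehat\omega_0\int\omega k_\omega\Big]+\cO(\alpha^4)=4J+\cO(\alpha^4).
\]
The energy is thus $\EB+(-1-4+2)N^3J+\cO(\alpha)$, and \eqref{eq:omp} gives the claim.
\end{proof}

\section{The three-body factor}\label{sec:three}

To cancel the term $U(h)$ in \eqref{eq:loc}, let $g$ be the solution with mean zero of $-\Delta g=h$ on $\Lambda^3$, and set $\cG=U(g)$. The kernel $g$ is real, symmetric, degenerate and translation invariant, and $-\Delta\cG=U(h)$. We write $g_{ijk}=g(x_i,x_j,x_k)$ and $g=\sum_pe^{ip\cdot x_1}g_p(x_2,x_3)$.

The Fourier coefficients of $h$ are supported on the triples $\bp=(p_1,p_2,p_3)\in(\Lambda_+^*)^3$ with $p_1+p_2+p_3=0$. There, with $p_*=\min_i|p_i|$,
\begin{equation}\label{eq:hp}
\widehat h_\bp=-\frac13\sum_{i<j}p_i\cdot p_j\,\widehat\omega_{p_i}\widehat\omega_{p_j},\qquad|\widehat h_\bp|\lesssim\frac{\alpha^2}{p_*|\bp|},\qquad\widehat g_\bp=\frac{\widehat h_\bp}{|\bp|^2}.
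\end{equation}

\begin{lemma}\label{lm:g}
We have
\begin{equation}\label{eq:gx}
|g|\lesssim\frac{\alpha^2}{r^2},\qquad|\nabla g|\lesssim\frac{\alpha^2}{r^3}\log\frac{2r}s ,
\end{equation}
\begin{equation}\label{eq:gp}
\|g_p\|\lesssim\alpha^2|p|^{-5/2},\qquad\|g\|\lesssim\alpha^2,\qquad\sum_p\|g_p\|\lesssim\alpha^{3/2},\qquad\sum_p|p|^3\|g_p\|^2\lesssim\alpha^3,
\end{equation}
and
\begin{equation}\label{eq:log}
6N^3\|\nabla g\|^2=\Big(\frac{112}3\pi^2-64\sqrt3\,\pi\Big)\fa^4\frac{\log N}N+\cO(\alpha).
\end{equation}
\end{lemma}

\begin{proof}
Consider a point of $\Lambda^3$ with parameters $s,r$. By \eqref{eq:h}, the average of $|h|$ over the ball of radius $t$ around it is $\lesssim\alpha^2(s+t)^{-1}(r+t)^{-3}$. At distance $t$, the Green function of $\Lambda^3$ is $\cO(t^{-7})$ and its gradient is $\cO(t^{-8})$. Multiplying the average by $t^2$, respectively by $t$, and summing over dyadic $t$ gives \eqref{eq:gx}.

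The first two bounds in \eqref{eq:gp} follow by summing \eqref{eq:hp}. For the other two we use the first bound when $|p|\le N$. When $|p|>N$ we use $\sum_p|p|^4\|g_p\|^2\le\|h\|^2\lesssim\alpha^2$ and the Cauchy-Schwarz inequality. Equation \eqref{eq:log} is proved in Appendix \ref{app:log}.
\end{proof}

The energy gained through the three-body factor will be the expectation of
\begin{equation}\label{eq:G2}
|\nabla\cG|^2=18\,U(|\nabla_1g|^2)+36\,U(k_4)+9\,U(k_5),
\end{equation}
where $k_4=\nabla_1g_{123}\cdot\nabla_1g_{124}$ and $k_5=\nabla_1g_{123}\cdot\nabla_1g_{145}$.

\begin{lemma}\label{lm:G2}
We have $\|FU(k_4)\|\lesssim\alpha^{1/2}$, $\|FU(k_5)\|\lesssim\alpha$ and
\[
\bE_N|\nabla\cG|^2=6N^3\|\nabla g\|^2+\cO(\alpha).
\]
\end{lemma}

\begin{proof}
From \eqref{eq:gx},
\begin{equation}\label{eq:g3}
\int|\nabla g|\,dx_3\lesssim\alpha^2d_{12}^{-1/2},\qquad\int|\nabla g|^2dx_3\lesssim\alpha^4d_{12}^{-3}.
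\end{equation}
Hence $\|k_4\|\lesssim\alpha^{5/2}$, and $\|\fp_1k_4\|$, $\|\fp_2k_4\|$ and $\|k_5\|$ are $\cO(\alpha^4\log N)$. Moreover, $\|\fp_1k_5\|^2=\sum_p|p|^4\|g_p\|^4\lesssim\alpha^8$. The kernel $k_4$ is degenerate in $x_3,x_4$, and $k_5$ is degenerate in $x_2,\dots,x_5$. Lemma \ref{lm:U} gives the first two claims.

By Lemma \ref{lm:R}, $|\mu_N^{(m)}-1|\lesssim\alpha\sum_{i<j}d_{ij}^{-1}$. Since $\int|\nabla g|^2/s\lesssim\alpha^3$, the first term in \eqref{eq:G2} has expectation $6N^3\|\nabla g\|^2+\cO(\alpha)$. For the second term, $\int k_4=0$, and $\int|k_4|/d_{ij}\lesssim\alpha^4$ for every pair. The latter follows from \eqref{eq:g3}, after applying the Cauchy-Schwarz inequality in $x_3$ or $x_4$ if the pair contains one of these variables. Thus $\bE_NU(k_4)=\cO(\alpha)$.
\end{proof}

Large values of $\cG$ are very unlikely.

\begin{lemma}\label{lm:tail}
There is a constant $L$ such that $\{|\cG|>L\}$ has Lebesgue measure $\cO(N^{-100})$.
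\end{lemma}

\begin{proof}
Let $t=\alpha^{3/4}$, $g'=\fq_1\fq_2\fq_3[g\one(r\le t)]$ and $g''=\fq_1\fq_2\fq_3[g\one(r>t)]$, so that $g=g'+g''$. We use Rosenthal's inequality for $U$-statistics (\cite[Sect.~2]{GLZ}, together with decoupling \cite[Ch.~3]{dlPG}). It implies that, for symmetric degenerate $k$ on $\Lambda^3$ and $q\ge2$,
\[
\|U(k)\|_q\le C_q\sum_{j=0}^3N^{j/q+(3-j)/2}\sup_{x_1,\dots,x_j}\|k(x_1,\dots,x_j,\cdot)\| .
\]
For $k=g''$ the four suprema are bounded by multiples of $\alpha^2$, $\alpha^2$, $\alpha^2t^{-1/2}$ and $\alpha^2t^{-2}$. So $\|U(g'')\|_q\le C_qN^{3/q-1/2}$, and $\{|U(g'')|>1\}$ has measure $\cO(N^{-100})$.

By \eqref{eq:gx} and translation invariance, $|g'|\lesssim\one(r\le t)+\alpha^2\one(s\le t)+\alpha^5$. Hence $|U(g')|\lesssim1+m^3$, where $m$ is the number of particles that have a neighbour within distance $t$. If $m\ge m_0$, the graph of such neighbours contains a forest with $l\in\{m_0,m_0+1\}$ vertices and at least $l/2$ edges. This event has measure $\lesssim\max_lN^lt^{3l/2}\lesssim N^{-m_0/8}$. We take $m_0=800$.
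\end{proof}

\section{Bounds on the trial state}\label{sec:trial}

Fix a smooth function $\Theta>0$, bounded together with its derivatives, such that $\Theta(t)=e^t$ for $|t|\le L+1$. Our trial state is
\begin{equation}\label{eq:Psi}
\Psi=F\,\Theta(\cG)\in\cQ_N .
\end{equation}
Let $\cR=\one(F>0)(-\Delta-\EB)\Psi$, so that $\langle\xi,(H_N-\EB)\Psi\rangle=\langle\xi,\cR\rangle$ for $\xi\in\cQ_N$. By \eqref{eq:loc}, we have $\cR=\cE\Psi$ on $\{|\cG|\le L\}$, with
\begin{equation}\label{eq:cE}
\cE=U(u)-U(h_1)-2\nabla\log F\cdot\nabla\cG-|\nabla\cG|^2 .
\end{equation}
Both $|\cR|$ and $|\cE|\Psi$ are everywhere bounded by $CN^{10}\sum_iF^{(i)}$. Lemmas \ref{lm:Z} and \ref{lm:tail} and H\"older's inequality therefore give
\begin{equation}\label{eq:RE}
\|\cR-\cE\Psi\|\lesssim N^{-2}.
\end{equation}

Because of triple collisions, we estimate $\cR$ in a norm weaker than that of $L^2$. For $X=(x_2,\dots,x_N)$ and a symmetric function $\xi$, define
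\[
W(x,X)=1+\sum_{j\ge2}\frac\alpha{d(x-x_j)},\qquad M_\xi(X)=\sup_{y\in\Lambda}\Big(\alpha^{-3}\int_{|x-y|\le2\alpha}\frac{|\xi(x,X)|^2}{W(x,X)^2}\,dx\Big)^{1/2},
\]
and $\|\xi\|_*=\|\xi\|+\|M_\xi\|$. The weight $W$ is absorbed by the Jastrow factor. Indeed, $f\le\exp(C\alpha-\alpha/(2d))$ by \eqref{eq:om}, so that
\begin{equation}\label{eq:W}
W(x_1,X)\prod_{j>m}f_{1j}\lesssim1\qquad\text{for fixed }m .
\end{equation}
We call a function $A$ on $\Lambda^N$ \emph{admissible} if $\int|\xi||A|F\lesssim N^{-1/2}\|\xi\|_*$ for all symmetric $\xi$. This holds in particular if $\|AF\|\lesssim N^{-1/2}$.

\begin{lemma}\label{lm:adm}
Let $\tau=\alpha^3s^{-2}r^{-3}(r/s)^{1/9}$. Let $k,\tilde k$ be translation invariant kernels on $\Lambda^3$ that agree whenever all three distances exceed $2\alpha$. Suppose that
\[
f_{12}f_{13}f_{23}|k|+|\tilde k|\lesssim\tau,\qquad\Big|\int\tilde k\Big|\lesssim\alpha^{7/2}.
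\]
Then $U(k)$ is admissible.
\end{lemma}

\begin{proof}
Let $S=\{s^2r\le\alpha^{3/2}\}$. This set contains all triples with $s\le3\alpha$.

We first treat $k\one_S$. By symmetry, we may restrict the integration to $s=d_{12}$. Then $r/2\le d_{23}\le r$, and on $S$ we have $d_{12}\le\min\{d_{23},\alpha^{3/4}d_{23}^{-1/2}\}$. The integral of $\tau$ over these values of $x_1$ is $\lesssim\varphi_{23}$, where
\[
\varphi=\alpha^3d^{-2}\min\big\{1,(\alpha^{1/2}/d)^{4/3}\big\},\qquad\|\varphi\|\lesssim\alpha^{5/2},\qquad\|\varphi\|_1\lesssim\alpha^{7/2}.
\]
We cover the range of $x_1$ by balls of radius $2\alpha$, on each of which $d_{12}$ varies by a bounded factor. With \eqref{eq:W}, the symmetry of $M_\xi$ and \eqref{eq:pos}, we obtain
\[
\begin{split}
\int|\xi||U(k\one_S)|F&\lesssim N^3\int M_\xi\,\varphi_{23}F^{(123)}dX\lesssim N\|M_\xi\|\,\Big\|\sum_{2\le j<l}\varphi_{jl}F^{(1jl)}\Big\|\\
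&\lesssim\big(N^2\|\varphi\|+N^3\|\varphi\|_1\big)\|M_\xi\|\lesssim N^{-1/2}\|M_\xi\| .
\end{split}
\]

Now let $k'=k\one_{S^c}=\tilde k\one_{S^c}$. On $S^c$ we have $r>\alpha^{1/2}$ and $s>\alpha^{3/4}r^{-1/2}\ge\alpha^{3/4}$. Dyadic summation over this range gives
\[
\|k'\|^2\lesssim\alpha^6\sum_{s,r}s^{-11/9}r^{-25/9}\lesssim\alpha^4 .
\]
Next, $\int|k'|dx_3\lesssim\alpha^3d_{12}^{-19/9}\one(d_{12}\ge\alpha^{3/4})$, and likewise for the other variables. Hence $\|\fp_ik'\|\lesssim\alpha^{5/2}$. Finally, for $i\ne j$, the function $\fp_i\fp_jk'$ is the constant $\int k'$, and $|\int k'|\lesssim|\int\tilde k|+\|\varphi\|_1\lesssim\alpha^{7/2}$. Lemma \ref{lm:U} yields $\|FU(k')\|\lesssim N^{-1/2}$.
\end{proof}

\begin{prop}\label{prop:trial}
For all symmetric $\xi$,
\begin{equation}\label{eq:res}
|\langle\xi,\cR\rangle|\lesssim N^{-1/2}\|\xi\|_* .
\end{equation}
Moreover, $\|\Psi-F\|\lesssim N^{-1/2}$ and
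\begin{equation}\label{eq:up}
\frac{\langle\Psi,H_N\Psi\rangle}{\|\Psi\|^2}=\EB-64\pi\Big(\frac{4\pi}3-\sqrt3\Big)\fa^4\frac{\log N}N+\cO(N^{-1}).
\end{equation}
\end{prop}

\begin{proof}
In view of \eqref{eq:RE}, the bound \eqref{eq:res} follows if $\cE$ is admissible. We insert in \eqref{eq:cE} the identities \eqref{eq:G2} and
\[
\nabla\log F\cdot\nabla\cG=6\,U(b_{12}\cdot\nabla_1g_{123})+3\,U(b_{14}\cdot\nabla_1g_{123}).
\]
The term $U(u)$ is admissible by \eqref{eq:u} and Lemma \ref{lm:U}. The terms $U(k_4)$ and $U(k_5)$ are admissible by Lemma \ref{lm:G2}.

To the kernels $h_1$, $b_{12}\cdot\nabla_1g$ and $|\nabla_1g|^2$ we apply Lemma \ref{lm:adm}, choosing for $\tilde k$ the kernels $\tilde h_1$, $\tilde b_{12}\cdot\nabla_1g$ and $|\nabla_1g|^2$. The pointwise bounds follow from \eqref{eq:h} and \eqref{eq:gx}. The first integral vanishes because $\tilde b$ and $\nabla f$ are odd, the second because $g$ is degenerate, and the third is $\cO(\alpha^4\log N)$.

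It remains to consider $b_{14}\cdot\nabla_1g_{123}$. We begin with $k=\tilde b_{14}\cdot\nabla_1g_{123}$, which is degenerate in $x_2,x_3,x_4$. Let $\tilde b_p$ be the Fourier coefficients of $\tilde b$. By \eqref{eq:gp} and the Sobolev inequality,
\[
\|\fp_1k\|^2\le\sum_p|\tilde b_p|^2p^2\|g_p\|^2\lesssim\alpha^4\|\tilde b\|_{6/5}^2\lesssim\alpha^6 .
\]
In the degenerate part $\fq_1\fq_2\fq_3\fq_4k$ we may replace $k$ by its symmetrization in $x_1,x_4$, which is $k'=\frac12\tilde b_{14}\cdot(\nabla_1g_{123}-\nabla_4g_{423})$. We have
\[
\|k'\|^2\le\sum_pp^2\|g_p\|^2\int|\tilde b(y)|^2|1-e^{ip\cdot y}|^2dy\lesssim\alpha^2\sum_p|p|^3\|g_p\|^2\lesssim\alpha^5 .
\]
Lemma \ref{lm:U} gives $\|FU(k)\|\lesssim N^{5/2}\alpha^3+N^2\alpha^{5/2}\lesssim N^{-1/2}$.

For the part involving $b-\tilde b$, we use $f|b-\tilde b|\lesssim\alpha^{-1}\one(|x|\le2\alpha)$. Let $Y=\sum_{3\le j<l}\nabla_1g_{1jl}$. Lemma \ref{lm:U}, applied at fixed $x_1$, shows that $\|YF^{(12)}\|\lesssim N\|\nabla g\|$. With \eqref{eq:W} and the Cauchy-Schwarz inequality, first in $x_1$ and then in $X$, this part contributes at most
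\[
\frac{CN^2}\alpha\int_{|x_1-x_2|\le2\alpha}\frac{|\xi|}W|Y|F^{(12)}\lesssim N^2\alpha^2\|M_\xi\|\,\|YF^{(12)}\|\lesssim\alpha(\log N)^{1/2}\|M_\xi\| .
\]
Hence $\cE$ is admissible.

To compute the energy, observe that
\[
M_{F\cG}\lesssim F^{(1)}\sup_{x_1}|\cG|\lesssim F^{(1)}\Big(|U(g)|+\sum_p|U(g_p)|\Big),
\]
where $U$ on the right refers to the particles $2,\dots,N$. Lemma \ref{lm:U} and \eqref{eq:gp} give $\|F\cG\|_*\lesssim N^{-1/2}$. Since $|\Theta(\cG)-1|\lesssim|\cG|$, we get $\|\Psi-F\|\lesssim N^{-1/2}$. Using the admissibility of $\cE$ with $\xi=F\cG$, we also get
\[
\langle\Psi,(H_N-\EB)\Psi\rangle=\int\cE F^2+\cO(N^{-1}).
\]
Now $\cE F^2=F(-\Delta-\EB)F-\operatorname{div}(F^2\nabla\cG)-F^2|\nabla\cG|^2$, and the divergence integrates to zero. Proposition \ref{prop:F}, Lemma \ref{lm:G2} and \eqref{eq:log} give \eqref{eq:up}, because
\[
48\pi^2+\frac{112}3\pi^2-64\sqrt3\,\pi=64\pi\Big(\frac{4\pi}3-\sqrt3\Big).\qedhere
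\]
\end{proof}

\section{A priori bounds for hard spheres}\label{sec:apriori}

We now show that $\|\cdot\|_*$ is controlled by the energy norm
\[
\|\xi\|_E^2=\langle\xi,(H_N-E_N+1)\xi\rangle .
\]
From the preceding sections we use only the bound $E_N\le4\pi\fa N+C$. Let $\Pi^{>K}$ be the projection onto momenta $|p|>K$ of the first particle, and let $\Pi^{\le K}=1-\Pi^{>K}$. The density modes are denoted by $z_p=N^{-1/2}\sum_je^{ip\cdot x_j}$.

\begin{prop}\label{prop:apriori}
We have $E_N\ge4\pi\fa N-C$. For all $\xi\in\cQ_N$, $K\ge1$ and $p\in\Lambda_+^*$,
\begin{equation}\label{eq:apriori}
\langle\xi,\cN_+\xi\rangle+KN\|\Pi^{>K}\xi\|^2+\|z_p\xi\|^2+\|\xi\|_*^2\lesssim\|\xi\|_E^2 .
\end{equation}
\end{prop}

The proof uses two lemmas. For normalized $\xi\in\cQ_N$, let
\[
\fh=\|\xi\|_E^2\ge1,\qquad\nu_1=\|\fq_1\xi\|^2+\fh/N,\qquad\nu_2=\|\fq_1\fq_2\xi\|^2+\fh/N .
\]
Functions of $\cN_+$ do not preserve the hard-core condition. The first lemma replaces the usual localization in $\cN_+$.

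\begin{lemma}\label{lm:nu}
We have $\|\nabla_3\fq_1\xi\|^2\lesssim\nu_1$, $\|\nabla_3\fq_1\fq_2\xi\|^2\lesssim\nu_2$ and $\nu_2\lesssim N^{-2/17}\nu_1+\fh/N$.
\end{lemma}

\begin{proof}
We first check that $0\le E_n-E_{n-1}\le C$ for $n\le N$. The lower bound is clear. For the upper bound, let $\psi(X)$ be a real ground state of $H_{n-1}$, and let $m(x,X)=\min\{1,(\operatorname{dist}(x,X)/\alpha-1)_+\}$. Then $\|m(\cdot,X)\|\ge1/2$ and $\int|\nabla_{x,X}m|^2dx\lesssim N\alpha$. The function $\psi(X)m(x,X)/\|m(\cdot,X)\|$ satisfies the hard-core condition. Its energy is at most $E_{n-1}+C$, since the cross terms vanish by the normalization in $x$. Taking the root mean square over permutations makes it symmetric without raising the energy.

For $k=1,2$, let $H_{N-k}$ act on $x_{k+1},\dots,x_N$. The non-negative form $H_{N-k}-E_{N-k}$ commutes with $\fq_1,\dots,\fq_k$. Thus $\eta=\fq_1\cdots\fq_k\xi$ belongs to $L^2(\Lambda^k;\cQ_{N-k})$, and
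\begin{equation}\label{eq:remove}
\langle\eta,(H_{N-k}-E_{N-k})\eta\rangle\le\langle\xi,H_N\xi\rangle-E_{N-k}\lesssim\fh .
\end{equation}
Since $E_{N-k}\lesssim N$, this gives the first two claims.

For the third, we quote two results of Lieb, Seiringer and Yngvason \cite[Lemmas 1 and 2]{LSY}, at zero velocity. Let $Y=4\pi n\alpha^3/3$, with $n\ge Y^{-1/17}$. Let $\Omega_X$ be the set of points at distance at least $\alpha Y^{-5/17}$ from $X=(x_2,\dots,x_n)$. Then every normalized $\psi\in\cQ_n$ satisfies
\[
\frac1n\langle\psi,H_n\psi\rangle\ge(1-CY^{1/17})\Big(4\pi n\alpha+\int dX\int_{\Omega_X}|\nabla_1\psi|^2dx_1\Big).
\]
Furthermore, $\|\varphi-\int\varphi\|^2\lesssim\int_\Omega|\nabla\varphi|^2+|\Omega^c|^{1/2}\|\varphi\|_{H^1}^2$ for all $\varphi\in H^1(\Lambda)$ and $\Omega\subset\Lambda$. We take $n=N-1$. Then $Y\simeq N^{-2}$, $|\Omega_X^c|\lesssim Y^{2/17}$ and $E_n\le4\pi\fa N+C$. It follows that
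\[
\|\fq_1\psi\|^2\lesssim N^{-2/17}\|\psi\|^2+N^{-1}\langle\psi,(H_{N-1}-E_{N-1})\psi\rangle\qquad\text{for all }\psi\in\cQ_{N-1}.
\]
We apply this to $\psi=(\fq_1\xi)(x_1,\cdot)$, integrate over $x_1$ and use \eqref{eq:remove}.
\end{proof}

The second lemma is proved with a symmetrization argument of the kind used by Pickl \cite{Pi}.

\begin{lemma}\label{lm:pair}
Let $k(x_2,x_3)$ be degenerate, with $|k|\le|\gamma_{23}|$ for some $\gamma\in L^2(\Lambda)$. If $\eta,\eta'$ are symmetric in $x_2,\dots,x_N$, then
\[
|\langle\eta,k\eta'\rangle|\lesssim\|\gamma\|\,[\eta]\,[\eta'],\qquad\text{where }[\eta]^2=N^{-1}\|\eta\|^2+\|\fq_2\eta\|^2+\|\nabla_3\fq_2\eta\|^2 .
\]
\end{lemma}

\begin{proof}
Write $\eta=\fp_2\fp_3\eta+\eta^\perp$ with $\eta^\perp=\fq_2\eta+\fp_2\fq_3\eta$. The Sobolev inequality in $x_3$ gives $\int|\gamma_{23}||\eta^\perp|^2\lesssim\|\gamma\|_{3/2}[\eta]^2$. This controls $\langle\eta^\perp,k\eta'^\perp\rangle$.

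The vectors $\zeta_j=k(x_2,x_j)\fp_2\fp_j\eta'$, $j\ge3$, lie in the range of $\fq_2\fq_j$. Hence
\[
\langle\eta,\zeta_3\rangle=\frac1{N-2}\Big\langle\fq_2\eta,\sum_{j\ge3}\zeta_j\Big\rangle,\qquad|\langle\zeta_3,\zeta_4\rangle|=|\langle\fq_4\zeta_3,\fq_3\zeta_4\rangle|\le\|\gamma\|^2\|\fq_2\eta'\|^2 .
\]
Since also $\|\zeta_j\|\le\|\gamma\|\|\eta'\|$, we get $\|\sum_j\zeta_j\|\le N\|\gamma\|[\eta']$. The term with $\fp_2\fp_3$ acting on $\eta$ is handled in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Let $\|\xi\|=1$. We fix a large $K$, to be chosen independently of $N$. Until it is chosen, only the constants $C_K$ depend on it.

\emph{Step 1: completing the square.} Let $\sigma$ be the uniform probability measure on the sphere $|x|=\alpha$, so that $\widehat\sigma_p=\sin(\alpha|p|)/(\alpha|p|)$. Define
\[
\phi_K(x)=4\pi\alpha\sum_{|p|>K}\frac{\widehat\sigma_p}{p^2}e^{ip\cdot x},\qquad\Gamma(x)=(4\pi\alpha)^2\sum_{|p|>K}\frac{\widehat\sigma_p^2}{p^2}e^{ip\cdot x}.
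\]
By Newton's theorem, $\sigma*G=1/(4\pi\max\{|x|,\alpha\})+\cO(1)$. Hence
\begin{equation}\label{eq:Gam}
|\phi_K|\le C_K\alpha/d,\qquad\Gamma(0)\le4\pi\alpha+C\alpha^2,\qquad\|\Gamma\|\lesssim\alpha^2K^{-1/2}.
\end{equation}
Write $\xi=\sum_pe^{ip\cdot x_1}\xi_p(X)$ and set, for $j\ge2$,
\[
c_j(X)=\sum_{|p|\le K}\widehat\sigma_pe^{ip\cdot x_j}\xi_p(X),\qquad\zeta=\Pi^{>K}\xi+\sum_{j\ge2}c_j\,\phi_K(x_1-x_j).
\]
Thus $c_j$ is the mean of $\Pi^{\le K}\xi$ over the sphere $|x_1-x_j|=\alpha$. Since $\xi$ vanishes on this sphere, the mean of $\Pi^{>K}\xi$ is $-c_j$. In other words,
\[
\int\nabla\phi_K(x_1-x_j)\cdot\nabla_1\Pi^{>K}\xi\,dx_1=-4\pi\alpha\,c_j .
\]
Let $T=\|\nabla_1\Pi^{\le K}\xi\|^2+\|\nabla_1\zeta\|^2$. Expanding the second square, we obtain the identity
\begin{equation}\label{eq:square}
\frac{\langle\xi,H_N\xi\rangle}N=T+(N-1)\big(8\pi\alpha-\Gamma(0)\big)\|c_2\|^2-(N-1)(N-2)\langle c_2,\Gamma_{23}c_3\rangle .
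\end{equation}

\emph{Step 2: the off-diagonal term.} Suppose that $\widehat\gamma_p=0$ for $|p|\le K$. For $|p|,|p'|\le K$, the kernel $e^{-ip\cdot x_2}\gamma_{23}e^{ip'\cdot x_3}$ is then degenerate. By Lemma \ref{lm:nu}, $[\xi_0]^2\lesssim\nu_1$, and $[\xi_p]^2\lesssim\nu_2$ for $p\ne0$. Lemma \ref{lm:pair} gives
\begin{equation}\label{eq:off}
|\langle c_2,\gamma_{23}c_3\rangle|\lesssim\|\gamma\|\,(\nu_1+C_K\nu_2).
\end{equation}
This applies to $\gamma=\Gamma$. It also applies to $\gamma=\phi_{K'}*\phi_{K'}$ for $K'\ge K$. We have
\[
\Pi^{>K'}\xi=\Pi^{>K'}\zeta-\sum_{j\ge2}c_j\phi_{K'}(x_1-x_j),\qquad\|\phi_{K'}\|^2+\|\phi_{K'}*\phi_{K'}\|\lesssim\alpha^2/K'.
\]
With $\|c_2\|\le C_K$ and $\nu_2\ge1/N$, it follows that
\begin{equation}\label{eq:high}
\|\Pi^{>K'}\xi\|^2\lesssim K'^{-2}\,T+K'^{-1}(\nu_1+C_K\nu_2).
\end{equation}

\emph{Step 3: the diagonal term.} In $\|c_2\|^2$ we may replace $\widehat\sigma_p$ by $1$, at the cost $C_K\alpha^2$. For $p\ne0$ we have $\fp_2e^{ip\cdot x_2}\fp_2=0$. Therefore $\langle\xi_{p'},e^{i(p-p')\cdot x_2}\xi_p\rangle=\cO(\sqrt{\nu_1\nu_2})$ for distinct $p,p'\ne0$. For the same reason,
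\[
\langle\xi_0,e^{ip\cdot x_2}\xi_p\rangle+\langle\xi_{-p},e^{ip\cdot x_2}\xi_0\rangle=\langle\xi,e^{ip\cdot(x_2-x_1)}\xi\rangle+\cO(\sqrt{\nu_1\nu_2}).
\]
The expectation on the right is almost non-negative:
\begin{equation}\label{eq:zp}
\langle\xi,e^{ip\cdot(x_2-x_1)}\xi\rangle=\frac{\|z_p\xi\|^2-1}{N-1}\ge-\frac1{N-1}.
\end{equation}
Summing over the momenta, we find
\begin{equation}\label{eq:diag}
\|c_2\|^2\ge1-\|\Pi^{>K}\xi\|^2-C_K\sqrt{\nu_1\nu_2}.
\end{equation}

\emph{Step 4: conclusion.} By the last bound of Lemma \ref{lm:nu}, for $N$ large depending on $K$,
\[
C_K\nu_2\le C_K\sqrt{\nu_1\nu_2}\le K^{-1/2}\nu_1+C_K'\fh/N .
\]
We insert \eqref{eq:Gam}, \eqref{eq:off}, \eqref{eq:high} and \eqref{eq:diag} in \eqref{eq:square}. We also use $\|\fq_1\xi\|^2\le T+\|\Pi^{>K}\xi\|^2$. This gives the two inequalities
\[
\begin{split}
N^{-1}\langle\xi,H_N\xi\rangle&\ge4\pi\fa+(1-CK^{-2})T-CK^{-1/2}\nu_1-C_K\fh/N,\\
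\nu_1&\le CT+CK^{-1/2}\nu_1+C_K\fh/N .
\end{split}
\]
Now we fix $K$ so large that they imply
\[
\nu_1\lesssim T+\fh/N,\qquad\langle\xi,H_N\xi\rangle\ge4\pi\fa N+NT/2-C\fh .
\]
For a ground state, $\fh=1$, and we obtain $E_N\ge4\pi\fa N-C$. For general $\xi$ we have $\langle\xi,H_N\xi\rangle\le4\pi\fa N+C\fh$, hence $T+\nu_1\lesssim\fh/N$.

This bounds the first term in \eqref{eq:apriori}. It also bounds the second, by \eqref{eq:high} for large cutoffs and by the first term for bounded ones. The third term is bounded by \eqref{eq:zp} and Lemma \ref{lm:pair}, since $[\xi]^2\lesssim\nu_1$.

Finally, the definition of $\zeta$ and \eqref{eq:Gam} give $|\xi|\le|\zeta|+CW\|\xi(\cdot,X)\|$. As $\zeta$ has mean zero in $x_1$, the H\"older and Sobolev inequalities yield
\[
M_\xi(X)\lesssim\alpha^{-1/2}\|\nabla_1\zeta(\cdot,X)\|+\|\xi(\cdot,X)\| .
\]
Thus $\|M_\xi\|^2\lesssim NT+1\lesssim\fh$.
\end{proof}

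\section{Approximate excited states}\label{sec:exc}

By a polynomial we mean a polynomial in finitely many of the variables $z_p$, $p\in\Lambda_+^*$, with coefficients independent of $N$. We write $\partial_p=\partial/\partial z_p$. Under Lebesgue measure, the $z_p$ have bounded moments of all orders. They converge in law to centered complex Gaussians $\mathsf z_p$ with $\bE|\mathsf z_p|^2=1$, which are independent except for the relation $\mathsf z_{-p}=\overline{\mathsf z_p}$.

Let $l$ be the function in the proof of Lemma \ref{lm:Z}. Then $Nl\to-w$ in $L^2(\Lambda)$ and $N^2\int l\to-\|w\|^2/2$. For $\varphi$ with mean zero, $\|N^{-1}U(\varphi)\|\lesssim\|\varphi\|$. Approximating $w$ by trigonometric polynomials, we see that $F$ converges in law, jointly with the $z_p$, to the almost surely positive variable
\[
F_\infty=\exp\Big(-\frac14\|w\|^2-\frac12\sum_{p\in\Lambda_+^*}w_p(|\mathsf z_p|^2-1)\Big).
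\]
Since $\|\Psi-F\|\to0$ and $\|\Psi\|_4\lesssim1$, uniform integrability gives, for every polynomial $P$,
\begin{equation}\label{eq:clt}
\int\Psi^kP(z)\to\bE\big[F_\infty^kP(\mathsf z)\big],\qquad k=0,1,2 .
\end{equation}

Let $\bE'$ be the expectation with weight proportional to $F_\infty^2$. Under $\bE'$ the $\mathsf z_p$ are Gaussians of the same type, with variance $(1+2w_p)^{-1}=p^2/\varepsilon_p$. Let $P_\bn$ be the multiple of the Wick-ordered monomial $:\!\prod_pz_p^{n_p}\!:$ for this measure for which $F_\infty P_\bn(\mathsf z)$ has norm one. These functions form an orthonormal basis of the $L^2$ space of the $\mathsf z_p$. Moreover,
\begin{equation}\label{eq:OU}
\mathcal LP_\bn=\lambda_\bn P_\bn\qquad\text{for}\qquad\mathcal L=\sum_p\big(\varepsilon_pz_p\partial_p-p^2\partial_p\partial_{-p}\big),
\end{equation}
and the Ornstein-Uhlenbeck operator $\mathcal L$ has the quadratic form $\sum_pp^2\bE'|\partial_pP|^2$. We define
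\[
\Phi_\bn=\Psi\,P_\bn(z)\in\cQ_N .
\]
By \eqref{eq:clt}, these vectors are orthonormal in the limit $N\to\infty$. They are also complete, in the following sense.

\begin{lemma}\label{lm:compl}
For every $\delta>0$ there is a finite set $\mathcal I$ such that, for large $N$ and all $\xi\in\cQ_N$,
\[
\Big\|\xi-\sum_{\bn\in\mathcal I}\langle\Phi_\bn,\xi\rangle\Phi_\bn\Big\|\le\delta\|\xi\|_E .
\]
\end{lemma}

\begin{proof}
Consider the subspace of states with at most $m$ excited particles, all with momenta $|p|\le K$. By \eqref{eq:apriori}, the squared distance of $\xi$ from this subspace is $\lesssim(m^{-1}+K^{-1})\|\xi\|_E^2$. The subspace has an orthogonal basis consisting of a fixed number of vectors
\[
N^{-k/2}U\big(e^{ip_1\cdot x_1}\cdots e^{ip_k\cdot x_k}\big),\qquad k\le m,\quad0<|p_i|\le K,
\]
whose norms have positive limits. By inclusion-exclusion over coinciding indices, each of them equals $Q(z)+\cO(N^{-1/2})$ in $L^2$, for some polynomial $Q$.

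We can approximate $Q(\mathsf z)$ in $L^2$, as well as we like, by a finite combination of the $F_\infty P_\bn(\mathsf z)$. By \eqref{eq:clt}, the same combination of the $\Phi_\bn$ approximates $Q(z)$ for large $N$. So $\xi$ is close to the span of finitely many $\Phi_\bn$. The claim follows from their asymptotic orthonormality.
\end{proof}

\begin{lemma}\label{lm:quasi}
Let $\psi$ be a real normalized eigenfunction of $H_N$ with eigenvalue $\EB+\lambda$, where $\lambda=\cO(1)$. For every polynomial $P$ and every $\bn$,
\[
\|P(z)\psi\|_E\lesssim1,\qquad\big|(\lambda-\lambda_\bn)\langle\psi,\Phi_\bn\rangle\big|\lesssim N^{-1/2}.
\]
The constants depend on $P$, on $\bn$ and on the bound for $\lambda$.
\end{lemma}

\begin{proof}
The eigenvalue equation gives
\begin{equation}\label{eq:ims}
\langle P\psi,(H_N-\EB-\lambda)P\psi\rangle=\int\psi^2|\nabla P(z)|^2 .
\end{equation}
We have $|\nabla z_p|=|p|$ and $E_N-\EB=\cO(1)$. So $\|P\psi\|_E$ is bounded in terms of $\|P\psi\|$ and the $\|(\partial_pP)\psi\|$. On the other hand, $\|z_pP\psi\|\lesssim\|P\psi\|_E$ by \eqref{eq:apriori}. The first claim follows by induction on the degree.

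Next we show that, for fixed $p$,
\begin{equation}\label{eq:drift}
\|\nabla\Psi\cdot\nabla z_p+p^2w_pz_p\Psi\|\lesssim N^{-1/2}.
\end{equation}
We have
\[
\sqrt N\,\nabla\Psi\cdot\nabla z_p=\Psi\,U\big(ip\cdot(\nabla f+\beta)_{12}\,e^{ip\cdot x_1}\big)+3\Theta'(\cG)F\,U\big(ip\cdot\nabla_1g\,e^{ip\cdot x_1}\big).
\]
By Lemma \ref{lm:U}, the last term has norm $\lesssim N^{3/2}\|\nabla g\|+N^2\|g\|\lesssim1$. In the first term we may replace $e^{ip\cdot x_1}$ by $\frac12(e^{ip\cdot x_1}-e^{ip\cdot x_2})=\cO(d_{12})$. The part with $\beta$ then has norm $\cO(1)$, by \eqref{eq:pos} with $\varphi=\alpha^2/d^2$. The part with $\nabla f$ has a kernel of norm $\cO(\alpha)$, so its degenerate component also contributes $\cO(1)$. Its remaining components give exactly $-\sqrt N(N-1)p^2\widehat\omega_pz_p\Psi$. With \eqref{eq:omp}, this proves \eqref{eq:drift}.

Let $P=P_\bn$. On $\{F>0\}$,
\[
(-\Delta-\EB)\Phi_\bn=P\cR-\Psi\Delta P(z)-2\sum_p(\partial_pP)\nabla\Psi\cdot\nabla z_p ,
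\]
and
\[
-\Delta P(z)=\sum_pp^2\big(z_p\partial_p-\partial_p\partial_{-p}\big)P+N^{-1/2}\sum_{p+q\ne0}p\cdot q\,z_{p+q}\,\partial_p\partial_qP .
\]
We take the scalar product with $\psi$. By \eqref{eq:res} and \eqref{eq:apriori}, $|\langle\overline P\psi,\cR\rangle|\lesssim N^{-1/2}\|\overline P\psi\|_E$. The first claim, \eqref{eq:drift} and \eqref{eq:w} now give
\[
\lambda\langle\psi,\Phi_\bn\rangle=\langle\psi,\Psi\,\mathcal LP_\bn\rangle+\cO(N^{-1/2}).
\]
The second claim follows from \eqref{eq:OU}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Part (iii) is contained in Proposition \ref{prop:apriori}.

To prove (ii), let $\psi_j$ be real orthonormal eigenfunctions belonging to the $E_N^{(j)}$. The differences $E_N^{(j)}-\EB$ are bounded from below, by Proposition \ref{prop:apriori}. Suppose that $E_N^{(j)}-\EB\to\lambda<\infty$ along a subsequence. Lemmas \ref{lm:compl} and \ref{lm:quasi} then show that
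\begin{equation}\label{eq:span}
\operatorname{dist}\big(\psi_j,\operatorname{span}\{\Phi_\bn:\lambda_\bn=\lambda\}\big)\to0 .
\end{equation}
Along a further subsequence, the same applies to $\psi_0,\dots,\psi_{j-1}$, with limits at most $\lambda$. So there are at least $j+1$ indices $\bn$ with $\lambda_\bn\le\lambda$. This proves
\begin{equation}\label{eq:liminf}
\liminf_{N\to\infty}\big(E_N^{(j)}-\EB\big)\ge\lambda^{(j)} .
\end{equation}

With \eqref{eq:up}, we conclude that $E_N-\EB\to0$. By \eqref{eq:span}, $\|\psi_0-\Psi/\|\Psi\|\|\to0$ for a suitable choice of sign. All polynomials have bounded expectations in both states. Hence $\int\psi_0^2\,Q(z)\to\bE'Q(\mathsf z)$ for every polynomial $Q$.

We now use the trial states $P\psi_0$, with $P$ in the span of the $P_\bn$ belonging to $\lambda^{(0)},\dots,\lambda^{(j)}$. The function $|\nabla P(z)|^2$ equals $\sum_pp^2|\partial_pP|^2$ plus $N^{-1/2}$ times a polynomial. By \eqref{eq:ims}, \eqref{eq:OU} and the min-max principle, $\limsup(E_N^{(j)}-E_N)\le\lambda^{(j)}$. Together with \eqref{eq:liminf}, this shows that $E_N^{(j)}-\EB\to\lambda^{(j)}$.

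By \eqref{eq:span}, for each large $N$ one of the finitely many $\Phi_\bn$ with $\lambda_\bn=\lambda^{(j)}$ satisfies $|\langle\psi_j,\Phi_\bn\rangle|\ge c_j>0$. Lemma \ref{lm:quasi} gives $|E_N^{(j)}-\EB-\lambda^{(j)}|\le C_jN^{-1/2}$. Subtracting the case $j=0$ proves (ii).

To prove (i), write $\Psi=c\,\psi_0+\zeta$ with $\zeta\perp\psi_0$. By (ii), the spectral gap of $H_N$ is bounded away from zero. Since $E_N-\EB\to0$, we find with \eqref{eq:res} and \eqref{eq:apriori} that
\[
\|\zeta\|_E^2\lesssim\langle\zeta,(H_N-\EB)\zeta\rangle=\langle\zeta,(H_N-\EB)\Psi\rangle\lesssim N^{-1/2}\|\zeta\|_E .
\]
Thus $\|\zeta\|_E^2\lesssim1/N$, which also justifies Remark 3. Consequently
\[
0\le\frac{\langle\Psi,H_N\Psi\rangle}{\|\Psi\|^2}-E_N=\frac{\langle\zeta,(H_N-E_N)\zeta\rangle}{\|\Psi\|^2}\lesssim\frac1N ,
\]
and \eqref{eq:main} follows from \eqref{eq:up}. \qed

\appendix

\section{Properties of the pair function}\label{app:two}

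\begin{proof}[Proof of Lemma \ref{lm:f}]
By \eqref{eq:w}, $w_p=4\pi\fa/p^2-(4\pi\fa)^2/|p|^4+\cO(|p|^{-6})$. So $w$ differs from $4\pi\fa G-(4\pi\fa)^2G*G$ by a $C^2$ function. Near the origin, $G-1/(4\pi|x|)$ and $G*G+|x|/(8\pi)$ are smooth. Hence $|\nabla v|\lesssim1$ and $|\nabla^2v|\lesssim1/|x|$ there, and $w$ is $C^2$ elsewhere. Let
\[
\kappa(x)=\sum_pp^2w_p^2e^{ip\cdot x}=\frac{4\pi\fa^2}{|x|}+\cO(1).
\]
From \eqref{eq:w} we also obtain
\begin{equation}\label{eq:v0}
\Delta w=4\pi\fa+\kappa\quad\text{for }x\ne0,\qquad-4\pi\fa\,v(0)=e_\Lambda\fa^2+4\pi\fa\sum_pw_p^2 .
\end{equation}

For $|x|>\alpha$, the definition of $\theta$ turns \eqref{eq:f} into
\[
f=\theta\big[1-\alpha/|x|-(1-\chi(|x|/\alpha))(v-v(0))/N\big].
\]
This gives the pointwise statements on $f$, $\omega$ and $D$. The bound on $k_\omega$ follows from $d^{-2}*d^{-2}\lesssim d^{-1}$. The distribution $-\Delta\omega+D$ is the uniform measure of mass $4\pi\theta\alpha$ on the sphere $|x|=\alpha$. In particular, $p^2|\widehat\omega_p|\lesssim\alpha$.

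The functions $\delta\omega=\omega-\theta w/N$ and $\delta D=D-\theta(4\pi\fa+\kappa)/N$ are bounded by $C\alpha|x|^{-1}\one(|x|\le3\alpha)$. So their $L^1$ norms are $\cO(\alpha^3)$ and their $L^2$ norms are $\cO(\alpha^{3/2})$. This gives the formula for $\widehat\omega_p$. The same two norm bounds hold for
\[
N\big(k_\omega-\theta^2\kappa/N^2\big)=N\,\delta\omega*(-\Delta)(\omega+\theta w/N),
\]
because the last factor is a measure of total variation $\cO(\alpha)$. For $|x|\ge\alpha$ we have $\omega=\alpha/|x|+\cO(\alpha)$. Therefore
\[
J=\int_{\alpha\le|x|\le1/2}\frac{\alpha^2}{|x|^2}\,\frac{4\pi\alpha^2}{|x|}\,dx+\cO(\alpha^4)=16\pi^2\alpha^4\log N+\cO(\alpha^4).
\]
In the same way,
\[
\int D\omega^2=NJ+\cO(\alpha^3),\qquad\int D\omega=N^{-2}\sum_pp^2w_p^3+\cO(\alpha^3).
\]

By \eqref{eq:w}, the contribution of the momentum $p$ to \eqref{eq:EB} equals
\[
p^2w_p-4\pi\fa+(4\pi\fa)^2/p^2=p^2(2w_p^3+w_p^4)=4\pi\fa w_p^2+p^2w_p^3 .
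\]
With \eqref{eq:v0}, this gives $\EB=4\pi\fa\theta(N-1)+N(N-1)\int D\omega+\cO(\alpha)$. Writing $D/f=D+D\omega/f$, we arrive at
\[
u=\frac{D\omega}f-\int D\omega+c_N\alpha^2\kappa+u',
\]
where $c_N$ is a bounded constant, $\|u'\|_1\lesssim\alpha^3$ and $\|u'\|\lesssim\alpha^{3/2}$. The norm bounds in \eqref{eq:u} follow from $|D\omega/f|\lesssim\alpha^2/d^2$. Since $\int\kappa=0$, $\int\kappa f^2=\cO(\alpha)$ and $\int f^2=1+\cO(\alpha^2)$, we finally get
\[
\int u=\int\frac{D\omega^2}f+\cO(\alpha^3),\qquad\int uf^2=-\int D\omega^2+\cO(\alpha^3).
\]
This completes the proof of \eqref{eq:u}.
\end{proof}

\section{The logarithmic three-body sum}\label{app:log}

\begin{proof}[Proof of \eqref{eq:log}]
We have $\|\nabla g\|^2=\sum_\bp\widehat h_\bp^2/|\bp|^2$. The terms with $|\bp|>N$ contribute at most $\|h\|^2/N^2\lesssim\alpha^4$. For $0<|p|\le N$, \eqref{eq:omp} gives $\widehat\omega_p=4\pi\alpha p^{-2}(1+\cO(p^{-2}+\alpha|p|))$. We replace $\widehat\omega_p$ by $4\pi\alpha/p^2$ in \eqref{eq:hp}. Summing over dyadic values $p_*\simeq m$ and $|\bp|\simeq M$, the error is bounded by
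\[
C\alpha^4\sum_{1\le m\le M\le N}\frac mM\big(m^{-2}+\alpha M\big)\lesssim\alpha^4 .
\]

The vectors $p_1,p_2,p_3$ are the sides of a triangle. If $\varrho$ is its circumradius, Heron's formula gives
\[
-\sum_{i<j}\frac{p_i\cdot p_j}{p_i^2p_j^2}=\frac{2|p_1\times p_2|^2}{p_1^2p_2^2p_3^2}=\frac1{2\varrho^2}.
\]
(This is Melnikov's identity for the Menger curvature \cite{Me}.) The summand has thus become $(4\pi\alpha)^4/(36\varrho^4|\bp|^2)$. It is $\cO(\alpha^4|\bp|^{-6})$, and its gradient is $\cO(\alpha^4p_*^{-1}|\bp|^{-6})$. Up to an error $\cO(\alpha^4)$, we may therefore replace the sum by $(2\pi)^{-6}\int dp_1dp_2$ over the region $1\le|\bp|\le N$.

Let $A_1,A_2,A_3$ be the angles of the triangle and $l_i=|p_i|=2\varrho\sin A_i$. For rotation invariant integrands,
\[
dp_1dp_2=8\pi^2l_1l_2l_3\,dl_1dl_2dl_3=8\pi^2(l_1l_2l_3)^2\,\frac{d\varrho}\varrho\,dA_1dA_2 .
\]
At fixed angles, the integral of $d\varrho/\varrho$ equals $\log N$. We obtain
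\[
6N^3\|\nabla g\|^2=\frac{256}3\,I\,\fa^4\frac{\log N}N+\cO(\alpha),\qquad I=\int_{\substack{A_1,A_2>0\\A_1+A_2<\pi}}\frac{\prod_i\sin^2A_i}{\sum_i\sin^2A_i}\,dA_1dA_2 .
\]

The integrand is even and $\pi$-periodic in $(A_1,A_2)$, so $I$ is $\pi^2/2$ times its mean over $[0,\pi]^2$. Put $A=A_1$, $c=\cos A$ and $y=\cos(A_2-A_3)$. Then
\[
\Sigma:=\sum_i\sin^2A_i=2-c^2+cy,\qquad\sin A_2\sin A_3=\frac{y+c}2=\frac{\Sigma-2\sin^2A}{2c}.
\]
At fixed $A$, the means of $\Sigma$ and $1/\Sigma$ over $A_2$ are $2-c^2$ and $1/(\sin A\sqrt{4-c^2})$. Hence
\[
I=\frac\pi4\int_0^{\pi/2}\Big[3\sin^2A+2-\frac2{c^2}+\frac{4\sin^5A}{c^2\sqrt{4-c^2}}\Big]dA .
\]
The first two terms integrate to $7\pi/4$. The last two have the primitive $-2\tan A+(c^{-1}+2c)\sqrt{4-c^2}$, which equals $3\sqrt3$ at $A=0$ and tends to zero as $A\to\pi/2$. Thus $I=7\pi^2/16-3\sqrt3\,\pi/4$, and \eqref{eq:log} follows.
\end{proof}

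\end{document}
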